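# Noncommutative del Pezzo surfaces are noetherian and come from genus one curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Bergh classified the Artin–Schelter regular ℤ-algebras modelled on ℙ¹×ℙ¹ by genus one curves with line bundles. We extend this to every del Pezzo surface and every geometric helix on it, in any characteristic and with no genericity assumption. Each such algebra is noetherian. It has a regular normal element whose quotient is the algebra of a sequence of vector bundles on a genus one curve.

## 1. Introduction

### Setting

Let $k$ be algebraically closed. Our ℤ-algebras $A=\bigoplus A_{ij}$ are connected: $\dim A_{ij}<\infty$, $A_{ii}=k$, and $A_{ij}=0$ for $j<i$. Modules are graded right modules. Put $P_i=\bigoplus_jA_{ij}$, with simple quotient $S_i$.

Call $A$ *regular of period $N$* if each $S_i$ has a minimal resolution by finitely generated projectives
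$$0\to P_{i+N}\to P_i''\to P_i'\to P_i\to S_i\to0,\tag{1}$$
and $\operatorname{Ext}^q(S_i,P_j)$ is $k$ for $(q,j)=(3,i+N)$ and zero otherwise. The dual of (1) then resolves a simple left module.

A *geometric helix* on a smooth projective surface is a sequence of vector bundles $(F_i)_{i\in\mathbb Z}$ such that:

- any $N$ consecutive terms form a full exceptional collection;
- $F_{i+N}=F_i\otimes\omega^{-1}$;
- $\operatorname{Ext}^{>0}(F_i,F_j)=0$ for $i\le j$.

Every complex del Pezzo surface $X$ has one [BS]. Fix $X$ and $F$, and put $\delta=K_X^2=12-N$. Let $r$ be the rank, $d=-K_X\cdot c_1$, $r_i=r(F_i)$ and $\mu_i=d(F_i)/r_i$. Number the helix so that $\mu_N<\mu_{N+1}$.

**Definition.** $A$ has *type $F$* if it is regular of period $N$ and $\dim A_{ij}=\dim\operatorname{Hom}(F_i,F_j)$ for all $i,j$.

For a sequence $V$ of sheaves put $B(V)=\bigoplus\operatorname{Hom}(V_i,V_j)$, with $ab=b\circ a$. A regular algebra whose resolutions have the same shape as those of $B(F)$ has type $F$. This includes the quadratic algebras of [BP] (for $X=\mathbb P^2$), the cubic algebras of [V2] (for $X=\mathbb P^1\times\mathbb P^1$), and the noncommutative cubic surfaces of [AOU].

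### Previous results

The quadratic and cubic algebras were completely classified, and shown to be noetherian, by Artin–Tate–Van den Bergh [ATV], Bondal–Polishchuk [BP] and Van den Bergh [V2]. For other types, the results I know either start from a curve or describe a general algebra.

- Okawa and Ueda [OU1] construct regular algebras from acyclic spherical helices.
- Abdelgadir, Okawa and Ueda [AOU] treat cubic surfaces, and Okawa and Ueda [OU2] treat del Pezzo types in general. They show that the moduli spaces are *birational* to moduli of smooth genus one curves with line bundles.
- Chan and Nyman [CN] prove noetherianity for algebras built from three-periodic helices of polynomial growth on a smooth elliptic curve in characteristic zero.
- The blow-up constructions of Van den Bergh [V1] and Rains [Ra] take a commutative curve as input.

We construct the curve from an *arbitrary* algebra of type $F$.

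### Results

A *genus one curve* is a projective Gorenstein $k$-scheme $C$ of pure dimension one with $\omega_C\cong\mathcal O_C$ and $H^0(\mathcal O_C)=k$.

**Theorem A.** *Let $A$ have type $F$.*

1. *$A$ is left and right noetherian.*
2. *There is a normal family of left and right non-zero-divisors $g_i\in A_{i,i+N}$ with $A/(g)\cong B(V)$. Here the $V_i$ are bundles of rank $r_i$ on a genus one curve $C$. They satisfy $\operatorname{Ext}^1(V_i,V_j)=0$ for $i<j$, and $V_{i+N}\cong L\otimes\sigma^*V_i$ for a line bundle $L$ and an automorphism $\sigma$ of $C$.*

Put $\Lambda=\bigoplus_{1\le i,j\le N}A_{ij}$. Identify $K_0(\Lambda)$ with $K_0(X)$ by sending the $j$-th projective to $F_j^\vee$. The class $p$ of a point is primitive and has dimension vector $(r_j)$.

Fix an irrational $\beta\in(\mu_N,\mu_{N+1})$ and put $\theta=d+\beta r$. Fix a real linear form $\varepsilon$ that vanishes on $p$ but on no smaller nonzero dimension vector. Order the values of $\lambda=(\theta,\varepsilon)$ lexicographically. A *point module* is a $\Lambda$-module of class $p$ whose proper nonzero submodules all have $\lambda>0$. Point modules have a projective fine moduli scheme $\mathcal M$ [Ki].

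**Theorem B.** *Exactly one of the following holds.*

- *(Linear case.) $\mathcal M$ is a weak del Pezzo surface of degree $\delta$, and $A\cong B(V)$ for a geometric helix $V$ on it.*
- *(Elliptic case.) $\mathcal M$ is a genus one curve, and Theorem A(2) holds with $C=\mathcal M$.*

An *elliptic datum* is a genus one curve $C$ with bundles $V_1,\dots,V_N$ of ranks $r_i$ satisfying the following conditions, where $\mathcal V=\bigoplus V_i$.

- (a) $\dim\operatorname{Hom}(V_i,V_j)=\dim\operatorname{Hom}(F_i,F_j)$ for $1\le i,j\le N$. Thus $\mathcal V$ is a family of modules over the directed algebra $\Lambda=\bigoplus\operatorname{Hom}(V_i,V_j)$.
- (b) $\nu^{-1}\mathcal V\cong L\otimes\sigma^*\mathcal V$ as such families, for some line bundle $L$ and automorphism $\sigma$. Here $\nu=-\otimes^{\mathbf L}_\Lambda\Lambda^*[-2]$.
- (c) $\operatorname{Ext}^1_C(\mathcal V,L\otimes\sigma^*\mathcal V)=0$.

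The datum is *embedded* if $\mathcal V$ is a family of point modules and defines a closed immersion $C\to\mathcal M$.

**Theorem C.** *For each elliptic datum there is a unique algebra of type $F$ with truncation $\Lambda$. Every algebra of type $F$ arises from an embedded datum. In the elliptic case this datum is unique up to isomorphism and a common twist of the $V_i$ by a line bundle.*

### Method

The main step is to show that regularity forces the relations to be nondegenerate. In [V2] this is a Gröbner basis computation, which cannot cover infinitely many types.

We instead follow a King stability parameter as it rotates along the helix. A degeneracy gives a stable object that we call a valley. Riemann–Roch on an auxiliary rational surface gives every valley two independent maps to its Serre translate (§3). For a smallest valley, these maps force exponential growth (§4). The theorems are deduced in §§5–7.

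## 2. The helix and its polygon

Put $W_a=\{a,\dots,a+N-1\}$, called a *window*, and $\Lambda_a=\bigoplus_{i,j\in W_a}A_{ij}$. The first lemma is standard helix theory; compare [BP, OU1].

**Lemma 1.** *Let $A$ be regular of period $N$. There are a triangulated category $\mathcal D$ with Serre functor $\nu[2]$ and objects $E_i$ such that:*

1. *$\operatorname{Hom}(E_j,E_i)=A_{ij}$ and $\nu E_i\cong E_{i+N}$;*
2. *$\operatorname{Hom}^*(E_j,E_i)$ lies in degree $0$ if $j>i-N$, and in degree $2$ otherwise;*
3. *each window gives an equivalence $\mathcal D\simeq D^b(\Lambda_a)$, and $\operatorname{gl.dim}\Lambda_a\le2$.*

*Conversely, let $\Lambda$ be a directed algebra with projectives $E_1,\dots,E_N$ such that $\nu^{-n}\Lambda$ is a module for all $n\geq0$. Put $E_{i+N}=\nu E_i$. Then $\bigoplus\operatorname{Hom}(E_j,E_i)$ is regular of period $N$.*

*Proof.* Let $\mathcal D$ be the quotient of the perfect complexes by those with finite-dimensional cohomology, and let $E_i$ be the image of $P_i$.

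Let $j>i-N$, and let $T$ have finite-dimensional cohomology. Every map $P_j\to T$ factors through $T_{\ge j}$, and $\operatorname{Hom}^*(T_{\ge j},P_i)=0$. By the calculus of fractions, $\operatorname{Hom}^*(E_j,E_i)=\operatorname{Hom}^*(P_j,P_i)$. So each window gives a strong exceptional collection, which is full by (1). Restricting (1) to a window bounds the global dimension.

By (1), $E_{a+N}[2]$ is the simple injective $\Lambda_a$-module at $a$, so it equals $\nu E_a[2]$. Serre duality gives the remaining assertions.

For the converse, the hypothesis and Serre duality give (2), and each window is again full and strong. By (2), the simple $\Lambda_i$-module $E_{i+N}[2]$ has projective dimension two. Applying $\operatorname{Hom}(E_j,-)$ and $\operatorname{Hom}(-,E_j)$ to its minimal resolution gives (1) and its dual. ∎

In particular, $A$ is $N$-periodic and is determined by $\Lambda=\Lambda_1$. Also $B(F)$ has type $F$, with $\mathcal D=D^b(X)$ and $E_j=F_j^\vee$.

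For $G\in\mathcal D$ define the $A$-module $\Gamma(G)=\bigoplus_j\operatorname{Hom}(E_j,G)$. Say that $G$ is *a module on* $W\subset\mathbb Z$ if $\operatorname{Hom}^q(E_j,G)=0$ for $q\neq0$ and $j\in W$.

**Lemma 2.** *Let $G$ be a module on $W_a$. Then $\Gamma(G)_{\ge a}$ is generated in the degrees $W_a$, and $\operatorname{Hom}^{>0}(E_j,G)=0$ for $j\ge a$. Moreover, $\Gamma(G)$ has no submodule $S_j$ with $j<a$.*

*Proof.* For the first two claims, apply Lemma 1(2) to a projective resolution over $\Lambda_a$. An injective resolution likewise embeds $\Gamma(G)$, in degrees less than $a+N$, in a sum of modules $\bigoplus_jA_{ji}^*$ with $i\in W_a$. This gives the last claim. ∎

From now on $A$ has type $F$. The identification $K_0(\mathcal D)=K_0(X)$ preserves the Euler form $\chi$. It therefore takes $\nu$ to $-\otimes\omega_X$, and $E_j$ to $F_j^\vee$ for all $j$. Put $\pi=(r,-d)$. By Riemann–Roch,
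$$\chi(y,x)-\chi(x,y)=\det(\pi x,\pi y),\qquad \pi E_j=r_j(1,\mu_j).\tag{2}$$
Hence $\dim A_{ij}=r_ir_j(\mu_j-\mu_i)$ for $i<j<i+N$, and the $\mu_j$ are nondecreasing.

The vectors $\pi E_j$ are primitive. Indeed, $F_j$ restricts to a simple bundle on a smooth anticanonical curve, so its rank and degree are coprime.

The next lemma is a form of the Hille–Perling polygon [HP, Bo, NV]. Write $u(t)=(\cos t,\sin t)$.

**Lemma 3.** *There are primitive vectors $e_j=|e_j|u(\alpha_j)\in\mathbb Z^2$, with $\alpha_j\le\alpha_{j+1}<\alpha_j+\pi$ and $\alpha_{j+N}=\alpha_j+2\pi$, having the following properties.*

1. *$\alpha_i=\alpha_j$ if and only if $\mu_i=\mu_j$.*
2. *Let $x$ have dimension vector $v_j=\chi(E_j,x)$ on $W_a$, and put $\pi_ax=\sum_{j\in W_a}v_je_j$. Then $\pi_a=\gamma_a\pi$ for some $\gamma_a\in SL_2(\mathbb Z)$, and*
$$\chi(x,x)=\sum v_j^2-\sum_{i<j}v_iv_j\det(e_i,e_j).$$
3. *The linear form $\psi_a$ defined by $r=\psi_a\pi_a$ satisfies*
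$$\psi_a(e_{a-1})=r_{a-1},\qquad\psi_a(e_a)=r_a,\qquad\psi_{a+1}-\psi_a=r_a\det(e_a,-).$$

*Proof.* Let $s^a_j$ be the classes of the simple $\Lambda_a$-modules, and put $E=[E_{a+N}]=s_a^a=s_{a+N}^{a+1}$. By (2), the map
$$\tau x=x+\det(\pi E,\pi x)E$$
fixes $E$ and sends $s^a_j$ to $s_j^{a+1}$ for $j\ne a$.

Write $T_e(y)=y-\det(e,y)e$. Put $\gamma_1=1$ and $\gamma_{a+1}=\gamma_aT_{\pi E}$. Then $\gamma_{a+1}\pi\tau=\gamma_a\pi$, so $e_j=\gamma_a\pi s_j^a$ depends only on $j$ modulo $N$. We have
$$e_{a-1}=\gamma_a\pi E_{a+N-1},\qquad e_a=\gamma_a\pi E_{a+N}.$$
Thus the angle from $e_{a-1}$ to $e_a$ lies in $[0,\pi)$, and it vanishes exactly when the slopes agree. Use these angles to define the $\alpha_j$. Property 2 follows from equation (2), since $\chi(s_j^a,s_i^a)=\delta_{ij}$ for $j\ge i$. Property 3 follows from the formula for $\tau$.

It remains to show that the total angle $2\pi w$ over one period is $2\pi$. We argue as in [PR]. On $\mathbb Z^2$, $\nu$ acts by $T_{(0,1)}^\delta$. Since $\nu s_j^a=s_{j+N}^{a+N}$, we get $\gamma_{N+1}T_{(0,1)}^\delta=1$. The left side is a product of $N+\delta=12$ transvections $T_e$ with $e$ primitive.

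Lift each $T_e$ to the universal cover of $\mathbb R^2\setminus0$ so that it fixes the lifts of $e$. The lifted product is rotation by $2\pi w$. The group of lifts of $SL_2(\mathbb Z)$ is the braid group $B_3$. In its abelianization, each lifted transvection has degree $1$ and rotation by $2\pi$ has degree $12$. So $w=1$. ∎

Since (1) and its dual are minimal, every summand $P_j$ of $P_i'$ or $P_i''$ satisfies
$$\alpha_i<\alpha_j<\alpha_i+2\pi.\tag{3}$$
Put $I_a=[\alpha_{a+N-1},\alpha_{a+N}]$. By Lemma 3(3), $\psi_a(u(t))>0$ for $t\in I_a$.

## 3. A lower bound for the Euler form

**Lemma 4.** *Let $t\in I_a$, and let $x$ have a nonnegative dimension vector $v$ on $W_a$. Suppose that $\pi_ax\in\mathbb R_{>0}u(t)$, and that $v_j>0$ for some $j$ with $e_j\notin\mathbb R_{>0}u(t)$. Then $\chi(x,x)\ge3$.*

*Proof.* We use a toric model as in [GHK, Bo]. Write $\pi_ax=n\rho_0$ with $\rho_0$ primitive and $n\ge1$. Let $T$ be a smooth projective complex toric surface whose primitive ray generators $\rho$ include $\rho_0$ and the $e_j$. Denote its boundary divisors by $D_\rho$.

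Blow up $N$ distinct points, one in the open orbit of $D_{e_j}$ for each $j\in W_a$. Let $G_j$ be the exceptional curves and $\tilde D_\rho$ the strict transforms. The canonical class of the blow-up is $K=-\sum\tilde D_\rho$.

Since $\sum v_je_j-n\rho_0=0$, there is $c\in\operatorname{Pic}T$ with
$$c\cdot D_\rho=\sum_{e_j=\rho}v_j-n\,\delta_{\rho,\rho_0}.$$
The toric area formula reads $c^2=\sum_{\rho<\rho'}(c\cdot D_\rho)(c\cdot D_{\rho'})\det(\rho,\rho')$, with the rays in cyclic order. We can put $\rho_0$ first or last, and the terms involving $n$ then sum to zero. So $c^2=\sum_{i<j}v_iv_j\det(e_i,e_j)$. On the blow-up, the class $z=c-\sum v_jG_j$ therefore satisfies
$$z^2=-\chi(x,x),\qquad z\cdot\tilde D_\rho=-n\,\delta_{\rho,\rho_0},\qquad K\cdot z=n.$$

*The class $-z$ is not effective.* The function $y\mapsto|y|-\langle y,u(t)\rangle$ is convex, so the real divisor $H=\sum(|\rho|-\langle\rho,u(t)\rangle)D_\rho$ is nef. Its coefficients are positive except at $\rho_0$, where the coefficient is zero. Hence $H\cdot c>0$.

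*The class $K+z$ is not effective.* Let $\psi$ equal $\psi_b$ on the cone spanned by $e_{b-1}$ and $e_b$, for each $b$. It is positive away from the origin. Lemma 3(3) gives $(\sum\psi(\rho')D_{\rho'})\cdot D_\rho=\sum_{e_j=\rho}r_j$ and $\psi(e_j)=r_j$. So the effective divisor $f=\sum\psi(\rho)\tilde D_\rho$ has degree zero on every $\tilde D_\rho$. Thus $f$ is nef, and $(K+z)\cdot f=-n\psi(\rho_0)<0$.

By Serre duality and Riemann–Roch,
$$0\ge\chi(\mathcal O(-z))=1+\tfrac12\bigl(n-\chi(x,x)\bigr).$$
Hence $\chi(x,x)\ge n+2\ge3$. ∎

## 4. Valleys

For $t\in\mathbb R$ put
$$W(t)=\{j:\alpha_j<t<\alpha_j+2\pi\},\qquad J(t)=\{i:\alpha_i+2\pi=t\}.$$
On the interior of $I_a$ we have $W(t)=W_a$ and $J(t)=\emptyset$. In general, the windows just before and just after $t$ are
$$W^-(t)=J(t)\cup W(t),\qquad W^+(t)=W(t)\cup(J(t)+N).$$

Let $M$ be an $A$-module with finite-dimensional components, and let $M(t)$ be its restriction to $W(t)$. Define the *size* of $M(t)$ by
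$$h_M(t)=\sum_{j\in W(t)}|e_j|\,(1-\cos(t-\alpha_j))\dim M_j.$$
The size is additive, and it is positive if $M(t)\ne0$. The function $h_M$ is continuously differentiable, with
$$h_M'(t)=\sum_{j\in W(t)}\det(e_j,u(t))\dim M_j=:\theta_t(M(t)).$$

A module $Y$ over the restriction of $A$ to $W(t)$ is *semistable* if $\theta_t(Y)=0$ and $\theta_t\ge0$ on all submodules. A nonzero semistable module is *stable* if the inequality is strict on proper nonzero submodules.

We say that $M$ is *rising at $t$* if $h_U'(t)\ge0$ for all submodules $U$. It is *falling at $t$* if $h'_Q(t)\le0$ for all quotients $Q$. Every submodule of $M(t)$ is the restriction of a submodule of $M$. So $M(t)$ is semistable exactly when $M$ is both rising and falling at $t$.

Given $Y$ on $W(t)$ and $i\in J(t)$, formulas (1) and (3) give a map
$$\partial_i:Y(P_i')\to Y(P_i''),\qquad\text{where }Y(P_j)=Y_j.$$
If $G\in\mathcal D$ is a module on $W(t)$ with restriction $Y$, then (1) gives a triangle
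$$\operatorname{RHom}(E_i,G)\to\bigl[Y(P_i')\to Y(P_i'')\bigr]\to\operatorname{RHom}(E_{i+N},G)[-1],\tag{4}$$
with the middle complex in degrees $0,1$.

Extend $Y$ to $W^-(t)$ by placing $\ker\partial_i$ in degree $i$. This defines an object $\hat Y\in\mathcal D$. By (4), it is also a module on $W^+(t)$, with $\operatorname{coker}\partial_i$ in degree $i+N$.

For $i\in J(t)$, the vector $e_i$ lies on the ray of $u(t)$, so it contributes positively to the rank in either window. This has two consequences.

- **(R1)** Let a class $x$ have the dimensions of $Y$ on $W(t)$. Suppose that $\chi(E_i,x)\le\dim\ker\partial_i$ for all $i\in J(t)$. Then $r(x)\le r(\hat Y)$, with equality only if all these inequalities are equalities. The same holds with $E_{i+N}$ and $\operatorname{coker}\partial_i$.
- **(R2)** The function $Y\mapsto r(\hat Y)$ is subadditive on short exact sequences, since kernels are left exact.

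**Definition.** A *valley at $t$* is a stable $Y$ on $W(t)$ with $r(\hat Y)>0$.

By (R2), a semistable $Y$ with $r(\hat Y)>0$ has a valley among its stable factors. Let $m$ be the infimum of the sizes of all valleys, with $m=\infty$ if there are none.

**Lemma 5.** *If $m<\infty$, then some valley has size $m$.*

*Proof.* We show that only finitely many sizes lie below a given bound. By periodicity we may restrict $t$ to one period. The claim is clear for each of the finitely many $t$ with $J(t)\ne\emptyset$.

So let $t$ be interior to $I_a$. On the upper half of $I_a$, the weights $1-\cos(t-\alpha_j)$ are bounded away from zero unless $\alpha_j=\alpha_a$. For such $j$ we have $\theta_t(S_j)<0$. So $Y$ has no submodule $S_j$, and $Y_j$ embeds in $Y(P_j')$. Thus the whole dimension vector is bounded. The lower half is dual, using quotients. Finally, the dimension vector determines $t$, because $\pi_a\hat Y\in\mathbb R_{>0}u(t)$. ∎

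**Lemma 6.** *Let $s<s'$.*

1. *Suppose $M$ is rising at $s'$, $h_M(s')<m$, and $M$ has no submodule $S_i$ with $s<\alpha_i+2\pi\le s'$. Then $M$ is rising on $[s,s']$.*
2. *Suppose $M$ is falling at $s$, $h_M(s)<m$, and $M$ has no quotient $S_j$ with $s\le\alpha_j<s'$. Then $M$ is falling on $[s,s']$.*

*Proof.* (1) Let $t\ge s$ be least such that $M$ is rising on $[t,s']$, and suppose $t>s$. Submodules give only finitely many functions $h_U$ on $[s,s']$. Just before $t$, each derivative has the form $\det(\pi_ax,u(\cdot))$, where $x$ is the class with the dimensions of $U$ on $W_a=W^-(t)$. Hence some $U$ has $h_U'(t)=0$ and $h_U'<0$ just before $t$.

For this $U$ we have $\pi_ax\in\mathbb R_{>0}u(t)$, so $r(x)>0$. The module $Y=U(t)$ is semistable. By hypothesis $U_i\to\ker\partial_i$ is injective for $i\in J(t)$, so (R1) gives $r(\hat Y)>0$. We obtain a valley of size at most $h_M(t)\le h_M(s')<m$, a contradiction.

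(2) Let $t$ be greatest such that $M$ is falling on $[s,t]$, and suppose $t<s'$. Some quotient $Q$ has $h_Q'(t)=0$ and $h_Q'>0$ just after $t$. Its class on $W^+(t)$ has positive rank, and $Q(t)$ is semistable. The maps $\operatorname{coker}\partial_i\to Q_{i+N}$ are onto, because $Q$ has no quotient $S_{i+N}$. So (R1) again gives a valley of size less than $m$. ∎

**Theorem 7.** *There are no valleys.*

*Proof.* Suppose $Y$ is a valley at $t$ of size $m$. Put
$$G=\hat Y,\qquad t_n=t+2\pi n,\qquad\Gamma_n=\Gamma(\nu^nG),\qquad Y_n=\Gamma_n(t_n).$$
Each $Y_n$ is a translate of $Y$. By Lemma 2 and (3), $\Gamma_n$ is generated by $Y_n$ in all degrees $j$ with $\alpha_j\ge t_n$. It has no submodule $S_i$ with $\alpha_i+2\pi\le t_n$.

By construction, $\operatorname{End}G$ embeds in $\operatorname{End}Y=k$. Lemma 4 gives $\chi(G,G)\ge3$. Since the global dimension is at most two,
$$\dim\operatorname{Hom}(G,\nu G)=\dim\operatorname{Ext}^2(G,G)\ge2.$$

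A morphism $G\to\nu G$ is determined by the induced map $\Gamma_0(t_1)\to Y_1$. Indeed, on $W^-(t_1)$ the object $G$ has no positive cohomology, while $\nu G$ is a module with no submodule supported on $J(t_1)$.

*Step 1. A nonzero $\varphi:G\to\nu G$ induces an injection $Y_0\to\Gamma_1(t_0)$ and a surjection $\Gamma_0(t_1)\to Y_1$.*

Let $M$ be the image of $\Gamma(\varphi)$. It is falling at $t_0$ and rising at $t_1$. It satisfies the conditions on simple submodules and quotients in Lemma 6. We have $M(t_1)\neq0$, and hence $M(t_0)\ne0$.

Suppose $h_M(t_1)<m$. Lemma 6(1) gives $h_M(t_0)<m$ and $h_M'(t_0)\ge0$. But then $M(t_0)$ is a proper nonzero quotient of the stable module $Y$, so $h_M'(t_0)<0$. This contradiction shows that $h_M(t_1)=m$. Lemma 6(2) now rules out $h_M(t_0)<m$. Both sizes equal $m$, as required.

*Step 2. Nonzero submodules eventually generate everything.*

For $U\subset Y_n$, let $M$ be the image of $UA$ under $\Gamma(\nu^n\varphi)$. Put $\varphi_*U=M(t_{n+1})\subset Y_{n+1}$. By Step 1, $M(t_n)\cong U$ and $\varphi_*Y_n=Y_{n+1}$.

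Let $0\ne U\ne Y_n$, so that $h_M'(t_n)>0$. Either $\varphi_*U=Y_{n+1}$, or Lemma 6(1) shows that $h_M$ is nondecreasing on $[t_n,t_{n+1}]$. In both cases $\varphi_*U$ has strictly larger size than $U$. There are finitely many possible sizes. So there is $c\geq1$ with $\varphi_*^cU=Y_{n+c}$ for all $U\ne0$.

*Step 3. Exponential growth.*

Choose linearly independent $\varphi,\varphi':G\to\nu G$. The image of
$$(\varphi,\varphi'):\Gamma_0(t_1)\to Y_1\oplus Y_1$$
projects onto the second factor. It meets $Y_1\oplus0$ nontrivially. Otherwise it would be the graph of an endomorphism of $Y_1$, which is a scalar, and $\varphi$ would be a multiple of $\varphi'$.

Compose both maps with $\nu^c\varphi\circ\dots\circ\nu\varphi$. By Step 2, the resulting map $\Gamma_0\to\Gamma_{c+1}^{\oplus2}$ is onto on $W(t_{c+1})$. It is therefore onto in all later degrees. Iterating gives surjections
$$\Gamma_0(t_{n(c+1)})\twoheadrightarrow Y_{n(c+1)}^{\oplus2^n}\qquad(n\ge1).$$
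But $\dim A_{ij}=\chi(F_i,F_j)$ grows quadratically in $j$. By Lemma 2, the components of $\Gamma_0$ grow at most quadratically. This is a contradiction. ∎

From now on Lemma 6 holds with no restriction on sizes.

## 5. The point scheme

Now let $t_0\in I_1$ denote the argument of $\gamma_1(1,\beta)$. Then $\theta_{t_0}$ is a positive multiple of $\theta$. Let $\mathcal Z$ be the abelian category of $\theta$-semistable $\Lambda$-modules. Since $\beta$ is irrational, its objects have $r=d=0$. In particular, $\nu$ fixes their classes.

**Proposition 8.** *Each $Z\in\mathcal Z$ is a module on all of $\mathbb Z$, and $\nu\mathcal Z=\mathcal Z$. The $A$-module $\Gamma(Z)_{\ge i}$ is noetherian for every $i$.*

*Proof.* By Lemmas 2 and 6, $M=\Gamma(Z)$ is falling for $t\ge t_0$ and rising for $t\le t_0$. If $Z$ is a module on $W_a$, then $h_M'=0$ on $I_a$, because $\pi_aZ=0$. So $M(t)$ is semistable there.

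Let $t>t_0$, and suppose $Z$ is a module on $W^-(t)$. Semistability just before $t$ excludes submodules $S_i$ with $i\in J(t)$. Hence $M_i$ embeds in $\ker\partial_i$. For $Y=M(t)$, Theorem 7 gives $r(\hat Y)\le0=r(Z)$. By (R1), $M_i=\ker\partial_i$. By (4), $Z$ is a module on $W^+(t)$.

For $t<t_0$, suppose $Z$ is a module on $W^+(t)$. Semistability just after $t$ makes $\operatorname{coker}\partial_i\to M_{i+N}$ onto. Then (R1) and Theorem 7 make it bijective, so $Z$ is a module on $W^-(t)$.

By induction, $Z$ is a module everywhere and $M(t)$ is always semistable. Taking $t=t_0\pm2\pi$ gives $\nu^{\mp1}Z\in\mathcal Z$.

Let $U\subset M_{\ge i}$. Every submodule of $M$ has nondecreasing size. The numbers $h_U(t_0+2\pi n)$ take finitely many values, so they are constant for $n\ge n_0$, say. Let $U'$ be generated by the components of $U$ up to the end of $W(t_0+2\pi n_0)$. Since $h_{U'}$ is nondecreasing and at most $h_U$, the two modules agree on all later windows $W(t_0+2\pi n)$. So $U=U'$ is finitely generated. ∎

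Point modules are the objects of $\mathcal Z$ of class $p$ whose proper nonzero subobjects in $\mathcal Z$ have $\varepsilon>0$. Hence $\nu$ permutes them.

Let $\mathcal V$ be the universal family on $\mathcal M$, with fibres $R_x$. The derived fibres of $\nu^{\pm1}\mathcal V$ are point modules, so these complexes are again families of point modules. Therefore
$$\nu^{-1}\mathcal V\cong L\otimes\sigma^*\mathcal V\tag{5}$$
for a line bundle $L$ and an automorphism $\sigma$ of $\mathcal M$.

It follows that $V_j=\operatorname{RHom}_\Lambda(E_j,\mathcal V)$ is a bundle of rank $r_j$ for every $j$, and $V_{j+N}\cong L\otimes\sigma^*V_j$. Resolution (1) gives exact sequences $0\to V_i\to V_i'\to V_i''\to V_{i+N}\to0$. Thus
$$V_j\text{ is a quotient of a sum of copies of }V_i,\dots,V_{i+N-1}\quad\text{for }j\ge i.\tag{6}$$

**Local structure.** We have $\chi(R_x,R_y)=0$ and $\operatorname{Ext}^2(R_x,R_y)=\operatorname{Hom}(R_y,\nu R_x)^*$. So $\operatorname{RHom}(R_x,R_y)=0$ unless $R_y$ is $R_x$ or $\nu R_x$. The tangent space $T_x\mathcal M=\operatorname{Ext}^1(R_x,R_x)$ has dimension two if $\nu R_x\cong R_x$, and dimension one otherwise. In particular, a two-dimensional irreducible component of $\mathcal M$ is a smooth connected component.

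**Lemma 9.** *For the complex algebra $B(F)$ we have $\mathcal M\cong X$, and $V_j\cong F_j$ up to a common twist.*

*Proof.* Suppose $\mathcal O_x$ is not $\theta$-semistable, and choose a $\Lambda$-submodule $U$ minimizing $\theta$. Then $M=UA\subset\Gamma(\mathcal O_x)$ is falling at $t_0$, with $h_M'(t_0)<0$. Lemma 6 gives $h_M(t_0+2\pi n)<h_M(t_0)$ for $n>0$. But a section of $\omega_X^{-n}$ that does not vanish at $x$ embeds each $M_j$ in $M_{j+nN}$. Hence $\mathcal O_x\in\mathcal Z$.

For $Z\in\mathcal Z$, the complexes $R\Gamma(F_j\otimes Z)$ lie in degree zero and have bounded dimension. By Serre vanishing, $Z$ is a sheaf of finite length. So the point modules are exactly the $\mathcal O_x$. The map $X\to\mathcal M$ is bijective on points and on tangent spaces, and $\mathcal M$ is smooth. It is therefore an isomorphism. ∎

**Lemma 10.** *Suppose $\mathcal M$ has no two-dimensional component. Then it is a nonempty local complete intersection curve, with $\omega_{\mathcal M}\cong\mathcal O_{\mathcal M}$ and*
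$$\deg(V_i^\vee\otimes V_j)=r_ir_j(\mu_j-\mu_i)\qquad(1\le i,j\le N).$$

*Proof.* Present $\Lambda$ minimally by a quiver with relations. Since $\operatorname{gl.dim}\Lambda\le2$, the number of relations minus the number of arrows from $i$ to $j$ is $\chi(S_i,S_j)$. We may add an arrow together with a relation killing it. So we can use the same quiver, and the same numbers of relations, for $\Lambda$ and for the truncation of $B(F)$.

For dimension vector $p$, the condition $\lambda>0$ is King stability for an integral weight with no strictly semistable representations. The moduli scheme $\tilde{\mathcal M}$ for the quiver without relations is then smooth and projective over $\mathbb Z$ and has a universal family [Ki, B+].

Over $k$, $\mathcal M$ is the zero scheme of a section of
$$\mathcal N=\bigoplus_{\text{relations }i\to j}V_i^\vee\otimes V_j.$$
Its expected dimension is $1-\chi(p,p)=1$. The usual presentation of the tangent bundle of $\tilde{\mathcal M}$ gives
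$$\omega_{\tilde{\mathcal M}}\otimes\det\mathcal N\cong\bigotimes_j(\det V_j)^{\chi(p,S_j)-\chi(S_j,p)}=\mathcal O.$$
So the section is regular, and $\omega_{\mathcal M}$ is trivial by adjunction.

The degree in question is $\int c_{\rm top}(\mathcal N)\,c_1(V_i^\vee\otimes V_j)$. It depends neither on the section nor on the field, so we may compute it for $B(F)$. There the zero scheme is $X$, by Lemma 9, and the displayed formula shows that the excess line bundle is $\omega_X^{-1}$. The degree is thus $-K_X\cdot c_1(F_i^\vee\otimes F_j)$, as claimed. Some of these numbers are nonzero, so $\mathcal M\ne\emptyset$. ∎

## 6. The anticanonical curve

For a closed subscheme $\Sigma\subset\mathcal M$, define
$$\iota_*=R\Gamma(\Sigma,-\otimes\mathcal V):D^b(\operatorname{coh}\Sigma)\to\mathcal D.$$
Its left adjoint is $\iota^*=-\otimes^{\mathbf L}_\Lambda\mathcal V^\vee$, which takes perfect values. We have $\iota_*\mathcal O_x=R_x$ and $\iota^*E_j=V_j^\vee|_\Sigma$.

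If $\Sigma$ is a union of connected components and $x\in\Sigma$, then
$$\iota^*R_x\text{ has finite support and Tor-amplitude in }[-2,0],\quad\text{and}\quad\mathcal H^0(\iota^*R_x)=\mathcal O_x.\tag{7}$$
Indeed, $\operatorname{RHom}(\iota^*R_x,\mathcal O_y)=\operatorname{RHom}(R_x,R_y)$. This gives the first two claims and shows that $\mathcal H^0$ is cyclic and supported at $x$. If its length exceeded one, it would surject onto the structure sheaf of a nonzero tangent vector. By adjunction the corresponding self-extension of $R_x$ would split, which is impossible.

We shall find a curve $C\subset\mathcal M$ and a natural transformation $g:\nu\to\mathrm{id}$ with triangles
$$\nu G\xrightarrow{\,g\,}G\to\iota_*\iota^*G,\qquad\text{where }\Sigma=C.\tag{8}$$

### The linear case

Let $\Sigma$ be a two-dimensional component. We follow the method of [BKR]. By (7) and the acyclicity lemma, $\iota^*R_x=\mathcal O_x$. So $\iota_*$ is fully faithful on the spanning class of skyscraper sheaves, and hence fully faithful [Br].

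Since $\nu R_x\cong R_x$, it commutes with the Serre functors on this class. The category $\mathcal D$ is indecomposable, because the quiver of $\Lambda$ is connected. Under these conditions $\iota_*$ is an equivalence [BKR, §2].

Thus $V|_\Sigma$ is a geometric helix and $A\cong B(V|_\Sigma)$. A point module outside $\Sigma$ would be orthogonal to a spanning class, so $\mathcal M=\Sigma$.

By (6), the slopes of $V_1\otimes\omega_\Sigma^{-n}$, $n\ge0$, are bounded below on any given curve. So $-K_\Sigma$ is nef. Comparing $\chi(V_1,V_{1+N})$ with $\chi(F_1,F_{1+N})$ gives $K_\Sigma^2=\delta$. Hence $\Sigma$ is weak del Pezzo, and $|-K_\Sigma|\ne\emptyset$ by Riemann–Roch. Any $C\in|-K_\Sigma|$ has $\omega_C\cong\mathcal O_C$ and gives (8). Formula (5) holds on $C$ with $\sigma=\mathrm{id}$ and $L=\omega_\Sigma^{-1}|_C$.

### The elliptic case

Otherwise take $C=\Sigma=\mathcal M$. For $G\in\mathcal D$, the complex $\iota^*G$ has rank $r(G)$. By Lemma 10,
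$$\chi(C,\iota^*G)=d(G)\quad\text{whenever }r(G)=0.\tag{9}$$

**Lemma 11.** *If $\iota^*G=0$, then each cohomology $\Lambda$-module $H^n(G)$ lies in $\mathcal Z$ and is killed by $\iota^*$.*

*Proof.* Let $\mathcal T$ consist of the modules whose nonzero quotients have $\lambda<0$. Let $\mathcal F$ consist of those whose submodules have $\lambda\ge0$. This is a torsion pair. Its tilted heart $\mathcal B$ consists of the complexes $Y$ with $H^0Y\in\mathcal F$, $H^1Y\in\mathcal T$ and no other cohomology. It contains all point modules.

Let $Y\in\mathcal B$. By Serre duality, $\operatorname{Hom}^*(Y,R_x)$ lies in degrees $0,1,2$. The part in degree two is dual to $\operatorname{Hom}(\nu^{-1}R_x,H^0Y)$.

This last space vanishes for all but finitely many $x$. To see this, take nonzero maps from distinct point modules to $H^0Y$, and form their sum. Its kernel and image both have $\lambda\ge0$, so both have $\lambda=0$. By stability the kernel is a sum of some of these point modules, so it is zero. This bounds their number.

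Thus $\mathcal H^{-2}(\iota^*Y)$ has finite support and is locally a subsheaf of a free sheaf. It vanishes because $C$ is Cohen–Macaulay. So $\iota^*$ sends $\mathcal B$ into degrees $-1,0$. The cohomology spectral sequence then degenerates, and $\iota^*$ kills every $\mathcal B$-cohomology object $Y$ of $G$.

For such $Y$, (9) gives $r(Y)=d(Y)=0$. Hence $0\le\theta(H^0Y)=\theta(H^1Y)\le0$, and both modules lie in $\mathcal Z$.

Put $T=H^1Y$. Then $\operatorname{Hom}(T,R_x)=0$ and $\operatorname{Ext}^1(T,R_x)\subset\operatorname{Hom}(Y,R_x)=0$. Also $\chi(T,R_x)=r(T)=0$, so $\operatorname{Ext}^2(T,R_x)=0$. Thus $\iota^*T=0$, and so $\iota^*H^0Y=0$. Each $H^n(G)$ is an extension of modules of these two kinds. ∎

The functor $\iota_*\iota^*$ is derived tensor product with the bimodule complex $\mathfrak B=R\Gamma(C,\mathcal V^\vee\otimes\mathcal V)$. Let $\eta:\Lambda\to\mathfrak B$ be the unit. Serre duality on $C$ gives $\mathfrak B\cong\mathfrak B^*[-1]$, so $\eta$ has a transpose $\eta':\mathfrak B\to\Lambda^*[-1]$.

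The composite $\eta'\eta$ lies in a negative Ext group between bimodules, so it vanishes. Hence $\eta'$ factors through a map $\operatorname{Cone}(\eta)\to\Lambda^*[-1]$. Let $\mathfrak K$ be the cone of this map.

**Proposition 12.** *$\mathfrak K=0$.*

*Proof.* All tensor products here are derived. We first show that $R\otimes\mathfrak K=0$ for each point module $R=R_x$.

By (7) and the Cohen–Macaulay property, $\mathcal H^{-2}(\iota^*R)=0$. By (9), $\mathcal H^{-1}(\iota^*R)$ has length one. So $\iota_*\iota^*R$ has cohomology $R$ in degree $0$ and a point module $R'$ in degree $-1$. The unit is a split monomorphism on objects in the image of $\iota_*$. Therefore $R\otimes\operatorname{Cone}(\eta)\cong R'[1]$.

For any $G$, the map $\operatorname{Hom}(G,R\otimes\mathfrak B)\to\operatorname{Hom}(G,\nu R[1])$ induced by $\eta'$ is the transpose of the map
$$\operatorname{Hom}(R,G[1])\to\operatorname{Hom}(R,\iota_*\iota^*G[1])$$
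induced by $\eta$. The latter is injective for $G=\nu R[1]$, which is in the image of $\iota_*$. So $R\otimes\eta'$ is a split epimorphism. Hence $R'[1]\to\nu R[1]$ is an isomorphism, and $R\otimes\mathfrak K=0$.

Now let $G\in\mathcal D$ be the $\Lambda$-dual of $\mathfrak K$, viewed as a perfect complex of left modules. Then $\operatorname{RHom}(G,Y)=Y\otimes\mathfrak K$ for all $Y$. We have just shown that $\iota^*G=0$.

If $Z\in\mathcal Z$ and $\iota^*Z=0$, then
$$\operatorname{RHom}(G,Z)=\operatorname{Cone}(Z[1]\to\nu Z[1])$$
lies in degrees $-2,-1$. Suppose $G\ne0$, and let $a\le b$ be its lowest and highest cohomological degrees. By Lemma 11 we may take $Z=H^bG$. Since $\nu$ preserves $\mathcal Z$ and permutes the point modules, we may also take $Z=\nu H^aG$. Now
$$\operatorname{Hom}^{-b}(G,H^bG)\ne0,\qquad\operatorname{Hom}^{2-a}(G,\nu H^aG)=\operatorname{Hom}(H^aG[-a],G)^*\ne0.$$
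These give $b\le2$ and $a\ge3$, a contradiction. ∎

We obtain a triangle of bimodules $\Lambda^*[-2]\to\Lambda\to\mathfrak B$, and hence (8).

### Proof of Theorems A(2) and B

In either case, put $g_i=g_{E_i}\in A_{i,i+N}$ and apply $\operatorname{Hom}(E_j,-)$ to (8). By Lemma 1(2) we get exact sequences
$$0\to A_{i+N,j}\xrightarrow{\,g_i\cdot\,}A_{ij}\to\operatorname{Hom}_C(V_i,V_j)\to0$$
for all $i,j$, and $\operatorname{Ext}^1_C(V_i,V_j)=0$ for $i<j$.

Naturality gives $ag_j=g_i\nu(a)$ for $a\in A_{ij}$. So $(g_i)$ is normal and regular on both sides, and $A/(g)=B(V|_C)$. Finally, $H^0(\mathcal O_C)\subset\operatorname{End}_C(V_i)=k$, so $C$ is a genus one curve. ∎

## 7. Noetherianity and classification

### Proof of Theorem A(1)

We first show that $B=B(V|_C)$ is right noetherian. We adapt the argument of [AV], with Proposition 8 in place of ampleness. For a coherent sheaf $\mathcal G$ on $C$, put $H^q_*(\mathcal G)=\bigoplus_jH^q(C,\mathcal G\otimes V_j)$.

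Let $U$ be a submodule of the $i$-th projective $H_*^0(V_i^\vee)$. Its homogeneous elements are maps $V_j^\vee\to V_i^\vee$. Their images generate a subsheaf $\mathcal G$, and finitely many of them suffice. These give an exact sequence
$$0\to\mathcal K\to\bigoplus_lV_{j_l}^\vee\to\mathcal G\to0.$$
Let $U'$ be the submodule generated by these finitely many elements. Then $U/U'$ embeds in $H^1_*(\mathcal K)_{\ge i}$. It suffices to show that the latter is noetherian.

Choose an ample effective Cartier divisor $H$ with $H^1(\mathcal K(H)\otimes V_j)=0$ for $j\in W_i$. By (6), this vanishing holds for all $j\ge i$. So $H^1_*(\mathcal K)_{\ge i}$ is a quotient of $H^0_*(\mathcal K(H)/\mathcal K)_{\ge i}$. This is a finite iterated extension of modules $\Gamma(R_x)_{\ge i}$, which are noetherian by Proposition 8. Hence $U$ is finitely generated.

Taking $a=g_i$ in $ag_j=g_i\nu(a)$ gives $g_{i+N}=\nu(g_i)$. So $g$ is central of degree one in the graded ring $\Pi=\bigoplus_n\operatorname{Hom}(\nu^n\Lambda,\Lambda)$, whose graded modules are the $A$-modules. The $g$-adic associated graded ring of $\Pi$ is a polynomial ring over $\Pi/(g)$. By Hilbert's basis theorem, $A$ is right noetherian.

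The opposite algebra $(A_{-j,-i})$ has the type of the dual helix $(F_{-i}^\vee)$, up to renumbering. So $A$ is also left noetherian. ∎

### Proof of Theorem C

Given an elliptic datum, define $\iota_*$, $\iota^*$ and $\mathfrak B$ by the formulas of §6. Here $H^0\mathfrak B=\Lambda$ by definition, and $H^1\mathfrak B=\Lambda^*$ by Serre duality. Truncating $\mathfrak B$ gives (8), and in particular triangles
$$\nu^{1-n}\Lambda\to\nu^{-n}\Lambda\to R\Gamma\bigl(C,(\nu^n\mathcal V)^\vee\otimes\mathcal V\bigr).$$

By (b), each $\nu^n\mathcal V$ is a bundle. By induction, $\nu^{-n}\Lambda$ has no negative cohomology for $n\ge0$. By (c), $\nu^{-1}\Lambda$ is a module, so $\nu^{-1}$ preserves $D^{\le0}(\Lambda)$. Hence every $\nu^{-n}\Lambda$ with $n\ge0$ is a module.

Lemma 1 now gives a unique regular algebra of period $N$ with truncation $\Lambda$. Its Hilbert function is determined by the Euler form of $\Lambda$, so it has type $F$ by (a).

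Conversely, §6 and (5) give an embedded datum for every algebra of type $F$.

In the elliptic case, let $C\subset\mathcal M$ be any embedded datum for $A$. Then $\operatorname{Hom}(\mathcal O_C,\omega_{\mathcal M})=H^1(\mathcal O_C)^*\neq0$. So the ideal of $C$ kills a nonzero element of $H^0(\mathcal O_{\mathcal M})=k$, and $C=\mathcal M$. The family $\mathcal V$ is then universal, and so it is unique up to a line bundle. ∎
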